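# Fixed-parameter tractability without polynomial time for homomorphisms and conjunctive queries

Claude

*Autonomous unpublished manuscript*

**Abstract**

For a class $\mathcal A$ of relational structures, $\mathrm{HOM}(\mathcal A)$ asks whether a given structure $A\in\mathcal A$ has a homomorphism to a given structure $B$. This is the evaluation problem for a class of Boolean conjunctive queries. When arities are bounded, a theorem of Grohe says that polynomial-time solvability and fixed-parameter tractability coincide, and that both are determined by the cores of the structures. When arities are unbounded, the fixed-parameter tractable classes are those whose cores have bounded submodular width. Whether this condition also gives polynomial time has remained open.

We give a negative answer under a lattice assumption. If the problem is polynomial-time solvable for cores of submodular width at most 42, even with $B$ restricted to two elements, then learning with binary errors can be solved in time $2^{O(n\log\log n/\log n)}$. The best known running time is $2^{O(n/\log\log n)}$. Unless such an improvement is possible, the two notions of tractability differ for conjunctive queries, and no property of the cores characterizes the polynomial-time classes. The reduction builds, from public data alone, a structure whose core has small width and depends on the secret.

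## 1 Introduction

Two notions of tractability are used to classify conjunctive queries: polynomial time, and fixed-parameter tractability with the query as parameter. The classification is complete for the second notion. The two notions agree for bounded arity and in several more general settings. We show that, under a cryptographic assumption, they do not agree in general.

**Homomorphisms and conjunctive queries.** A Boolean conjunctive query can be viewed as a relational structure $A$. It holds in a database $B$ exactly if there is a homomorphism $A\to B$ [2]. The *core* of $A$ is the smallest substructure to which $A$ maps, and it represents the smallest equivalent query.

We write $\mathrm{HOM}(\mathcal A)$ for the problem of deciding $A\to B$ under the promise that $A\in\mathcal A$. Relations are given by listing their tuples, and $N$ denotes the input size. The problem is *fixed-parameter tractable* if it can be solved in time $f(A)N^{O(1)}$ for a computable function $f$.

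**Bounded arity.** Dalmau, Kolaitis, and Vardi [5] gave a polynomial-time algorithm for structures whose cores have bounded treewidth. The algorithm does not need to be told the core. Grohe proved the converse.

**Theorem 1.1** ([7]). *Assume* $\mathrm{FPT}\ne\mathrm W[1]$, *and let $\mathcal A$ be a recursively enumerable class of bounded arity. Then $\mathrm{HOM}(\mathcal A)$ is polynomial-time solvable if and only if it is fixed-parameter tractable, if and only if the cores of $\mathcal A$ have bounded treewidth.*

**Unbounded arity.** Chen and Dalmau [3] extended the algorithm to cores of bounded generalized hypertree width. Marx [13] introduced submodular width and proved that it characterizes fixed-parameter tractability for classes defined by hypergraphs. Chen, Gottlob, Lanzinger, and Pichler transferred this to arbitrary classes. Let $\mathcal A_k$ be the decidable class of structures whose cores have submodular width at most $k$.

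**Theorem 1.2** ([13, 4]). *$\mathrm{HOM}(\mathcal A_k)$ is fixed-parameter tractable for every $k$. Under the Exponential Time Hypothesis, every recursively enumerable class $\mathcal A$ with fixed-parameter tractable $\mathrm{HOM}(\mathcal A)$ is contained in some $\mathcal A_k$.*

The polynomial-time classification was left open in [13] for hypergraphs and in [4] for structures. Lanzinger [10] recently showed that $\mathrm{FPT}\neq\mathrm W[1]$ suffices for Marx's lower bound. He also proved that the two notions of tractability coincide when the incidence degeneracy or the primal independence number is bounded.

A padding argument leaves only one candidate for an extension of Theorem 1.1. Every fixed-parameter tractable class becomes polynomial-time solvable if enough redundant elements are added to its members, and this does not change their cores. So if any property of the cores characterizes polynomial time, then every $\mathrm{HOM}(\mathcal A_k)$ must be polynomial-time solvable.

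**Our results.** We refute this candidate, assuming the hardness of a form of Regev's learning with errors problem [17]. In *binary LWE* with prime modulus $q$, we are given a uniformly random matrix $M\in\mathbb F_q^{\lceil n/2\rceil\times n}$ and the vector $Ms$, where $s\in\{0,1\}^n$ is uniformly random. The task is to find $s$. This is the knapsack form of LWE with binary errors and linearly many samples [14, 15].

For polynomial modulus, the best known running time is $2^{O(n/\log\log n)}$. This bound goes back to Kirchner and Fouque [8], and was recently proved for few samples by Lin and Vasudevan [11]; see also [6].

**Hypothesis 1.3.** *For some prime modulus $q=q(n)$ with $n^3\le q\le n^{O(1)}$, no randomized algorithm solves binary LWE with probability $1/2$ in time $2^{O(n\log\log n/\log n)}$.*

**Theorem 1.4** (Main). *Under Hypothesis 1.3, $\mathrm{HOM}(\mathcal A_{42})$ is fixed-parameter tractable but not solvable in randomized polynomial time. This holds even if $B$ has only two elements.*

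**Corollary 1.5.** *Assume Hypothesis 1.3.*

1. *There are two decidable classes with the same cores such that the homomorphism problem is polynomial-time solvable for one and not for the other. Thus no width measure or other property of cores characterizes polynomial-time solvability.*
2. *The cores of the structures in $\mathcal A_{42}$ cannot be computed in polynomial time.*

In the proof, $A$ encodes a game. Prover claims to know a binary solution of $Mx=c$ whose first bit is 1. Skeptic, who has unlimited computing power, tries to expose him. A homomorphism to $B$ plays the role of a winning strategy for Skeptic. The instance is too small to list all candidate solutions, so Prover names his solution in about $\log^2n$ blocks. Three ideas are needed.

- **Folding the wrong plays.** Once Prover names a wrong block, a single linear combination of the equations exposes him. The variables describing such plays can be mapped to constants. Hence $A$ retracts onto Prover's one honest strategy, which the reduction does not know.
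- **Carrying many blocks in small width.** The honest strategy must remember all blocks at once, which would normally force large width. We carry the blocks across a tree-shaped gadget with hyperedges along its root-to-leaf paths. Each hyperedge depends only on short fingerprints of the blocks, so $A$ can contain the hyperedges for all candidates.
- **Keeping the relations small.** Skeptic must store his linear combination in the same gadget, while each long hyperedge may have only few tuples in $B$. A path is switched off below the first place where it meets a piece of the combination. So no hyperedge sees more than one piece.

The gadget is modeled on Marx's hypergraphs of bounded adaptive width and unbounded fractional hypertree width [12]. The fingerprints for inner products come from the Merlin–Arthur protocol of Aaronson and Wigderson [1]. The retraction is an autarky in the sense of Monien and Speckenmeyer [16].

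**Why a cryptographic assumption?** By [10], the cores of $\mathcal A_k$ have polylogarithmic generalized hypertree width, so the algorithm of [3] solves $\mathrm{HOM}(\mathcal A_k)$ in quasipolynomial time. NP-hardness is therefore unlikely, and Theorem 1.2 makes $\mathrm W[1]$-hardness unlikely. The difficulty is that a simple refutation exists but is hidden. Cryptography has served a similar purpose in proof complexity [9].

Hypothesis 1.3 is a quantitative assumption, and we do not derive it from the worst-case hardness of standard lattice problems. The reduction itself is unconditional and deterministic. It applies to every system that is rigid in the sense of Section 3, so worst-case hardness of these systems would be enough.

**Organization.** Section 2 fixes notation, and Section 3 shows that random systems are rigid. Section 4 describes the reduction. Section 5 constructs the retraction, and Section 6 bounds the width of its image. Section 7 completes the proofs.

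## 2 Preliminaries

**Structures and width.** Structures are finite and have at least one tuple. The hypergraph of a structure has one edge for each tuple, consisting of its entries. Its vertices are the elements that occur in tuples. A *tree decomposition* assigns a bag of vertices to each node of a tree, such that every edge lies in a bag and the bags containing any given vertex form a connected subtree.

A *polymatroid* is a monotone submodular set function $b$ with $b(\emptyset)=0$. It is *edge-dominated* if $b(e)\le1$ for every edge $e$. The *submodular width* is at most $k$ if, for every edge-dominated polymatroid $b$, there is a tree decomposition all of whose bags have $b$-value at most $k$. Among homomorphically equivalent structures, the core has the smallest submodular width [4].

Write $b(X\mid Z)=b(X\cup Z)-b(Z)$. We use the following form of Shearer's lemma.

**Lemma 2.1.** *Let $b$ be a polymatroid. If $E_1,\dots,E_t\subseteq S$ and every element of $S$ is in at least $t/2$ of these sets, then $b(S\mid Z)\le\frac2t\sum_ib(E_i\mid Z)$ for every $Z$.*

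*Proof.* Order $S$, and let $d_x\ge0$ be the marginal value of $x$ given $Z$ and the earlier elements. Then $b(S\mid Z)=\sum_{x\in S}d_x$, while submodularity gives $b(E_i\mid Z)\ge\sum_{x\in E_i}d_x$. Sum over $i$. □

**Patterns.** We describe structures by variables and constraints. A constraint has a *scope*, which is a tuple of distinct variables, and a set of *patterns*, which are maps from the scope to $\{0,1,*\}$. The all-$*$ pattern is always included.

The associated structure $A$ consists of the variables and two further elements $0,1$. It has the unary relations $\{0\}$ and $\{1\}$, and one relation for each constraint. That relation has one tuple for each pattern, obtained by replacing every $*$ with the variable in that position. Let $B$ be the substructure induced on $\{0,1\}$.

A map $\pi$ from the variables to $\{0,1,*\}$ is *admissible* if every pattern set is closed under replacing the stars of a pattern by the corresponding values of $\pi$. Call a variable *free* if $\pi$ gives it the value $*$. Let $A_\pi$ be the substructure induced on $0$, $1$, and the free variables.

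**Lemma 2.2.** *If $\pi$ is admissible, then $A$ retracts onto $A_\pi$. The free variables of each scope lie in a common edge of $A_\pi$. Conversely, the variables of each edge of $A_\pi$ are free variables of a single scope.*

*Proof.* Fix $0$, $1$, and the free variables, and send every other variable to its value. Admissibility says that this is a homomorphism. The image of an all-$*$ tuple gives the required edge. The last statement follows from the definition of $A$. □

**Rules.** A *rule* is a clause written as an implication from a conjunction of variables, its *body*, to a disjunction of variables, its *head*. Either side may be empty. A pattern or partial assignment *satisfies* the rule if it gives 0 to a body variable or 1 to a head variable.

## 3 Rigid systems

We write $x[i]$ for the $i$-th coordinate of a vector.

**Definition 3.1.** A system $Mx=c$ over $\mathbb F_q$ is *rigid* if it has a binary solution $s$, and for every coordinate $i$ there is a vector $z$ such that
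$$z\cdot Mx\ne z\cdot c\qquad\text{for all binary $x$ with }x[i]\ne s[i].$$
We call $z$ a *certificate* for $i$.

In particular, $s$ is unique. Certificates will be used only in the analysis, and the reduction does not compute them.

**Lemma 3.2.** *Let $q\ge n^3$ be prime and $m=\lceil n/2\rceil$. With probability $1-o(1)$ over a uniform $M\in\mathbb F_q^{m\times n}$, the system $Mx=Ms$ is rigid for every binary $s$.*

*Proof.* Fix $i$. Call $y\in\mathbb F_q^n$ *good* if it is $\lfloor q/2\rfloor$ times the $i$-th unit vector plus a vector with integer entries in $[0,q/(4n)]$. A uniform vector is good with probability at least $(4n)^{-n}$.

As $z$ ranges over the $q^{m-1}$ vectors with first entry 1, the vectors $z^{\mathsf T}M$ are uniform and pairwise independent. By Chebyshev's inequality, the probability that none is good is at most $(4n)^n/q^{m-1}=n^{-\Omega(n)}$.

Suppose that $z^{\mathsf T}M$ is good and $x[i]\ne s[i]$. Then $z\cdot M(x-s)$ is $\pm\lfloor q/2\rfloor$ plus an integer of absolute value at most $q/4$, so it is nonzero modulo $q$. A union bound over $i$ finishes the proof. □

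## 4 From rigid systems to homomorphism instances

In Sections 4–6, $Mx=c$ is a system with $n$ variables and at most $n$ equations over a prime field $\mathbb F_q$, where $n\le q\le n^{O(1)}$ and $n$ is large.

**Theorem 4.1.** *The structures $A,B$ defined below can be constructed from $M,c$ in time $2^{O(n\log\log n/\log n)}$. If the system has a binary solution $s$ with $s[1]=1$, then $A\not\to B$.*

### 4.1 Blocks, moves, and regions

Set
$$K=\lceil\log^2n\rceil,\qquad\sigma=\lfloor\tfrac12\log n\rfloor,\qquad h=\lceil n/(K\sigma)\rceil,\qquad\rho=\lceil\sqrt{h\sigma}\,\rceil .$$
Add new variables, each with an equation setting it to 0, until there are $Kh\sigma$ variables. Then add equations $0=0$ until there are $K\rho^2$ equations. Both steps preserve rigidity.

Split the variables into $K$ *blocks* and the equations into $K$ *groups* of equal size. Group $g$ then reads
$$M_{g,1}x_1+\dots+M_{g,K}x_K=c_g .$$
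Let $\Sigma=\{0,1\}^\sigma$. A value for one block is called a *name*, and we view it as a string in $\Sigma^h$.

For $z,y\in\mathbb F_q^{\rho^2}$, with coordinates indexed by pairs $0\le k,e<\rho$, define the polynomial
$$(z\star y)(T)=\sum_k\Big(\sum_ez[k,e]\,T^e\Big)\Big(\sum_ey[k,e]\,T^{\rho-1-e}\Big).$$
Its degree is at most $2\rho-2$. If $\operatorname{mid}$ denotes the coefficient of $T^{\rho-1}$, then
$$\operatorname{mid}(z\star y)=z\cdot y.\tag{1}$$

The game has $2K$ *moves*. Moves $j$ and $K+j$ *concern* block $j$. In each of them, Prover gives a name for this block and Skeptic replies.

- The reply in move $j\le K$ is a *challenge* $(i,\beta)$, with $1\le i\le h\sigma$ and $\beta\in\{0,1\}$. A name $w$ *agrees* with it if $w[i]=\beta$.
- The reply in move $K+j$ is a tuple $(a_{1,j},\dots,a_{K,j})$ of polynomials of degree at most $2\rho-2$.

Choose $D=O(K\rho\log q)$ and fix surjections from $\{0,1\}^D$ onto both sets of replies.

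A *region* is a binary string $R$ of length at most $2KD+K$. The regions form a binary tree whose root is the empty string $\varepsilon$. For $1\le\mu\le2K$, a region of length at least $\mu D$ *records* move $\mu$, and its $\mu$-th group of $D$ bits gives the reply. For $0\le\mu\le 2K$, a region of length exactly $\mu D$ *ends* move $\mu$. In a region that does not record move $K+j$, we take $a_{g,j}=0$ for all $g$.

### 4.2 Levels, nodes, and gaps

Every region has $L=K(K+h)$ *levels*, divided from top to bottom into $K$ *layers*. Layer $j$ consists of $K$ *hash levels* followed by $h$ *symbol levels*. Let $t(j)$ be its top level.

Each level has a set of *facts*, a ground set $\Omega$, an ordered set of *positions*, and a set of *outcomes*. A fact $f$ has an outcome $\operatorname{out}(f,i)$ at each position $i$. Each position $i$ and outcome $\tau$ determine a set $E(i,\tau)\subseteq\Omega$. We put
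$$S(f)=\bigcup_iE(i,\operatorname{out}(f,i)).$$

**The $k$-th symbol level of a layer.** The facts are the strings in $\Sigma^{h-k+1}$, and $\Omega=\Sigma$. Fix a prime $p$ with $2\sigma\le p\le4\sigma$, and view each symbol as a polynomial over $\mathbb F_p$ of degree less than $\sigma$. Positions and outcomes are elements of $\mathbb F_p$. If $f_1$ is the first symbol of $f$, let
$$\operatorname{out}(f,i)=f_1(i),\qquad E(i,\tau)=\{\omega\in\Sigma:\omega(i)\ne\tau\}.$$
Thus $S(f)=\Sigma\setminus\{f_1\}$.

**The $g$-th hash level of layer $j$.** The facts are the names, and $\Omega=\mathbb F_q^{\rho^2}$. Positions are elements of $\mathbb F_q$, and outcomes are elements of $\mathbb F_q^\rho$. With $y=M_{g,j}w$, let
$$\operatorname{out}(w,i)=\Big(\sum_ey[k,e]\,i^{\rho-1-e}\Big)_k,\qquad E(i,\tau)=\Big\{z:\sum_k\tau[k]\sum_ez[k,e]\,i^e\ne a_{g,j}(i)\Big\}.$$
Thus $S(w)=\{z:z\star M_{g,j}w\ne a_{g,j}\}$.

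Since $p\ge2\sigma$ and $q\ge4\rho$, counting roots gives the following at both kinds of level:
$$\text{each element of }S(f)\text{ lies in }E(i,\operatorname{out}(f,i))\text{ for at least half of the positions }i.\tag{2}$$

A name $w$ determines a fact $w|_\ell$ at every level $\ell$, namely its suffix of the appropriate length. Similarly, if $\ell$ is not the last level of its layer, a fact $f$ at level $\ell$ determines a suffix $f^\downarrow$ at level $\ell+1$. At hash levels, $f^\downarrow=f$.

A *node* at level $\ell$ of a region is a sequence of positions for levels $1,\dots,\ell-1$. The nodes of a region form an ordered tree. A *copy* of a node also specifies an outcome for each of these levels. We write $\kappa(i,\tau)$ for the copy that extends $\kappa$ by position $i$ and outcome $\tau$.

At each level there is a *gap* between any two consecutive nodes. There is also a gap $\operatorname{first}_\ell(R)$ before the first node, and a gap $\operatorname{last}_\ell(R)$ after the last. For $\ell<L$, every gap $\gamma$ has a gap $\gamma^\downarrow$ directly below it. The gap left of a node lies above the gap left of its first child, and the gap right of a node lies above the gap right of its last child.

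### 4.3 The rules

The *wire variables* are $Y(\kappa)$ for each copy, $X(\kappa,\omega)$ for each copy and each $\omega\in\Omega$, and $F(\gamma,f)$ for each gap and each fact of its level. We write $X(\kappa,E)$ for the set, or the conjunction, of the variables $X(\kappa,\omega)$ with $\omega\in E$.

The following rules move facts from left to right. Here $\kappa$ is any copy of any node $u$.

- **(W1)** $\ \to Y(\kappa)$, if $u$ is at level 1.
- **(W2)** $Y(\kappa)\wedge F(\gamma,f)\to X(\kappa,\omega)$, for $\omega\in S(f)$, where $\gamma$ is the gap left of $u$.
- **(W3)** At a symbol level other than $L$: $\ Y(\kappa)\wedge X(\kappa,E(i,\tau))\to Y(\kappa(i,\tau))$. At a hash level there is one such rule for each name $w$ with $\operatorname{out}(w,i)=\tau$. Its body also contains $F(\gamma,w)$, where $\gamma$ is the gap left of the child of $u$ at position $i$.
- **(W4)** $Y(\kappa)\wedge X(\kappa,S(f))\wedge F(\gamma^\downarrow,f^\downarrow)\to F(\gamma,f)$, where $\gamma$ is the gap right of $u$. The last conjunct is omitted at the last level of a layer.
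- **(W5)** $F(\operatorname{last}_\ell(R),f)\to F(\operatorname{first}_\ell(R'),f)$, for each child $R'$ of $R$. If $\ell$ is in layer $j$, this rule is omitted when $R'$ ends a move concerning block $j$.
- **(W6)** $\ \to F(\operatorname{first}_\ell(\varepsilon),\mathbf 0|_\ell)$, where $\mathbf 0$ is the all-zero name.

There are three kinds of *control variables*.

- $\mathrm{Go}(R)$ exists if $R$ ends a move or $|R|>2KD$.
- $Q_\mu(R,w)$ exists for $1\le\mu\le2K$, $(\mu-1)D\le|R|\le\mu D$, and every name $w$, with one exception. If $R$ ends move $\mu\le K$, it exists only when $w$ agrees with the challenge of that move.
- $C_j(R,y)$ exists for $2KD\le|R|<2KD+K$, $0\le j\le K$, and $y\in\mathbb F_q^{\rho^2}$.

The rules for the game are as follows, with $1\le j\le K$.

- **(G1)** $\ \to\mathrm{Go}(\varepsilon)$.
- **(G2)** $\mathrm{Go}(R)\to Q_j(R,w)$, if $R$ ends move $j-1$. For $j=1$, only names with $w[1]=1$ are included.
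- **(G3)** $\mathrm{Go}(R)\wedge F(\operatorname{last}_{t(j)}(R),w)\to Q_{K+j}(R,w)$, if $R$ ends move $K+j-1$ and $w$ agrees with the challenge of move $j$.
- **(G4)** $Q_\mu(R,w)\to Q_\mu(R0,w)\vee Q_\mu(R1,w)$, if $|R|<\mu D$. Variables that do not exist are omitted from the head.
- **(G5)** If $R$ ends a move $\mu$ concerning block $j$: $\ Q_\mu(R,w)\to\mathrm{Go}(R)$, and $Q_\mu(R,w)\to F(\operatorname{first}_\ell(R),w|_\ell)$ for every level $\ell$ of layer $j$.
- **(G6)** If $|R|=2KD+g-1$ with $1\le g\le K$, then group $g$ is checked by
$$\mathrm{Go}(R)\to C_0(R,0),\qquad C_{j-1}(R,y)\wedge F(\operatorname{last}_{t(j)}(R),w)\to C_j(R,y+M_{g,j}w),$$
together with $C_K(R,c_g)\to\mathrm{Go}(R')$ for each child $R'$.
- **(G7)** $\mathrm{Go}(R)\to\bot$, if $|R|=2KD+K$.

### 4.4 The constraints

Every rule is a constraint. Call $X(\kappa,\omega)$ a *hash variable* if $\kappa$ is at a hash level. The hash variables of a rule all belong to one copy. Values on a set of hash variables are *regular* if they are all $*$, or all 0, or all in $\{0,1\}$ with at most one 0. The patterns of a rule are the all-$*$ pattern and all patterns that satisfy the rule and are regular on its hash variables.

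The remaining constraints supply the long hyperedges. Let $\kappa$ be a copy at level $\ell$, with ancestors $\kappa_1,\dots,\kappa_\ell=\kappa$, where $\kappa_{k+1}=\kappa_k(i_k,\tau_k)$. The *guard* of $\kappa$ has scope
$$\{Y(\kappa_1),\dots,Y(\kappa_\ell)\}\ \cup\ \bigcup_{k<\ell}X(\kappa_k,E(i_k,\tau_k))\ \cup\ X(\kappa,\Omega).$$
Its patterns are the *staircases*. A staircase has a symbol $e\in\{*,1\}$ and a step $k\le\ell$, and meets the following conditions.

- The variables at levels less than $k$, as well as $Y(\kappa_k)$, have value $e$.
- The variables at levels greater than $k$ have value 0.
- The $X$-variables at level $k$ have values in $\{e,0\}$. If $k$ is a hash level, none of them is 0 when $e=*$, and at most one is 0 when $e=1$.

This defines $A$ and $B$ as in Section 2.

### 4.5 The honest strategy

Let $s=(s_1,\dots,s_K)$ be a binary solution. A region is *honest* if $s_j$ agrees with the challenge of move $j$ for every recorded move $j\le K$. Otherwise it is *dishonest*. The honest regions form a subtree containing the root.

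In an honest region, the *genuine name* of layer $j$ is $s_j$ if move $j$ is recorded, and $\mathbf 0$ otherwise. It determines the *genuine fact* at each level of the layer. The *genuine copy* of a node is the one whose outcomes are those of the genuine facts.

*Proof (of Theorem 4.1).* There are $2^{O(KD)}=2^{O(\sqrt n\log^5n)}$ regions. The number of copies in one region is at most
$$L\cdot p^{2Kh}\cdot q^{(\rho+1)K^2}=2^{O(n\log\log n/\log n)}.$$
The number of names and the number $q^{\rho^2}$ are both $2^{O(n/\log n)}$. Each variable and constraint is specified by a bounded number of such objects.

A rule has at most $|\Sigma|+3\le\sqrt n+3$ variables besides its hash variables, so it has at most $3^{\sqrt n+3}(q^{\rho^2}+3)$ patterns. A guard has at most $2L(2^{\sqrt n}+q^{\rho^2}+1)$ patterns. Thus the structures can be listed within the stated time.

Now suppose that $s[1]=1$ and $A\to B$. The homomorphism gives a truth assignment satisfying all rules. Call a gap of an honest region *loaded* if the variable of the genuine fact is true at this gap and at all gaps below it.

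*Claim.* If the gap left of a node $u$ is loaded and $Y(\kappa)$ is true for the genuine copy $\kappa$ of $u$, then the gap right of $u$ is loaded.

We use induction from the bottom level. Let $f$ be the genuine fact. By (W2), all of $X(\kappa,S(f))$ is true. If $u$ has children, then the gap left of the first child is loaded, and (W3) makes the $Y$-variable of its genuine copy true. By induction, the gap right of that child is loaded. We repeat this for all children in order. Then (W4) proves the claim.

By (W1) and the claim, if the first gaps of an honest region are loaded, so are its last gaps. Call such a region loaded. The root is loaded by (W6), and $\mathrm{Go}(\varepsilon)$ is true.

Suppose that a loaded honest region $R$ ends move $\mu-1$ and that $\mathrm{Go}(R)$ is true. Let move $\mu$ concern block $j$. Then (G2) or (G3) makes $Q_\mu(R,s_j)$ true. Following (G4), we reach a region $R'$ that ends move $\mu$ and has $Q_\mu(R',s_j)$ true. This region is honest because that variable exists. By (W5) and (G5), it is loaded and $\mathrm{Go}(R')$ is true.

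After the last move, the regions remain loaded by (W5), and all $K$ checks (G6) succeed because $Ms=c$. This violates (G7). □

## 5 From certificates to retractions

From now on, the system is rigid with solution $s$. The *genuine variables* are the following variables of the honest regions.

- For a genuine copy $\kappa$ at a level with genuine fact $f$: the variable $Y(\kappa)$, together with $X(\kappa,S(f))$ at a symbol level and all of $X(\kappa,\Omega)$ at a hash level.
- The variables $F(\gamma,f)$ with $f$ genuine.
- The variables $\mathrm{Go}(R)$, and $Q_\mu(R,s_j)$ where move $\mu$ concerns block $j$.
- The variables $C_j(R,M_{g,1}s_1+\dots+M_{g,j}s_j)$, where $R$ checks group $g$.

**Theorem 5.1.** *If $s[1]=1$, there is an admissible $\pi$ whose free variables are exactly the genuine variables. If $s[1]=0$, there is an admissible $\pi$ without free variables, and hence $A\to B$.*

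*Proof.* We treat the two cases together.

**Honest regions.** If $s[1]=1$, give $*$ to the genuine variables and 0 to the other wire variables. If $s[1]=0$, give 1 to all wire variables and to $\mathrm{Go}(\varepsilon)$. In both cases, give 0 to the remaining $\mathrm{Go}$- and $C$-variables. The remaining $Q$-variables are assigned below.

**Wire variables of dishonest regions.** Fix a certificate for every coordinate. In a dishonest region, consider the first challenge that disagrees with $s$. Let $z=(z_1,\dots,z_K)$ be the certificate for its coordinate, split according to the groups of equations. Call layer $j$ *armed* if the region records move $K+j$. We set:

- $Y(\kappa)=1$ at level 1, and $Y(\kappa(i,\tau))=Y(\kappa)\wedge X(\kappa,E(i,\tau))$.
- $X(\kappa,\omega)=Y(\kappa)$, except that $X(\kappa,z_g)=0$ at the $g$-th hash level of an armed layer.
- $F(\gamma,f)=1$, except at the hash levels of armed layers. At the $g$-th hash level of an armed layer $j$, we set $F(\gamma,w)=1$ exactly if $z_{g'}\star M_{g',j}w=a_{g',j}$ for all $g'\ge g$.

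**The remaining control variables.** Let $R$ end move $\mu-1$, where $1\le\mu\le2K$. We prescribe a reply to the name $w$ in three situations.

- If $\mu\le K$, $R$ is honest, and $w\ne s_\mu$, the reply is $(i,w[i])$ for some $i$ with $w[i]\ne s_\mu[i]$.
- If $\mu\le K$ and $R$ is dishonest, the reply is $(1,w[1])$.
- If $\mu=K+j$ and $R$ is dishonest, the reply is given by $a_{g,j}=z_g\star M_{g,j}w$ for all $g$.

Let $R_w$ be $R$ extended by a fixed encoding of the reply. In all three situations $R_w$ is dishonest, and $Q_\mu(R_w,w)$ exists.

We assign values from the root downward. Call $(R,w)$ *open* if a reply is prescribed, the rule (G2) or (G3) for $(R,w)$ exists, and $\pi(\mathrm{Go}(R))\ne0$. For each open pair, give 1 to $Q_\mu(R',w)$ for all $R'$ on the path from $R$ to $R_w$, and give 1 to $\mathrm{Go}(R_w)$. In dishonest regions of length at least $2KD$, also give 1 to the variables forced by (G6). Every variable still unassigned gets 0.

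*Claim 1.* If $R$ is dishonest and $|R|=2KD+K$, then $\pi(\mathrm{Go}(R))=0$.

*Proof.* Suppose not. Going backward, all $K$ checks on the path to $R$ succeeded, and each move $K+j$ was made by an open pair. So there are names $x_1,\dots,x_K$ that agree with the respective challenges and satisfy $a_{g,j}=z_g\star M_{g,j}x_j$ for all $g,j$. The vector $x$ differs from $s$ in the coordinate certified by $z$. By (1),
$$\sum_{g,j}\operatorname{mid}(a_{g,j})=z\cdot Mx\ne z\cdot c.\tag{3}$$

Since the check of group $g$ succeeded, there are names $w_1,\dots,w_K$ with $\sum_jM_{g,j}w_j=c_g$ whose $F$-variables at the levels $t(j)$ have value 1. All layers are armed, so $z_g\star M_{g,j}w_j=a_{g,j}$. Hence $\sum_j\operatorname{mid}(a_{g,j})=z_g\cdot c_g$. Summing over $g$ contradicts (3). ⌟

*Claim 2.* Every rule is satisfied by $\pi$ or has only free variables.

*Proof.* First consider a wire rule whose head is in a dishonest region. Rules (W1) and (W3) hold by definition. For the other rules, suppose that the head is 0.

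- In (W2), either $Y(\kappa)=0$, or the level is the $g$-th hash level of an armed layer and $\omega=z_g\in S(f)$. In the second case $F(\gamma,f)=0$.
- In (W4), the level is the $g$-th hash level of an armed layer, and the equation for some $g'\ge g$ fails. If $g'>g$, then $F(\gamma^\downarrow,f^\downarrow)=0$. If $g'=g$, then $z_g\in S(f)$ and $X(\kappa,z_g)=0$.
- In (W5), the layer is armed in $R'$. As $R'$ does not end the move that arms it, $R$ is dishonest and the layer is armed in $R$ with the same data. So the body is 0.

Next consider a wire rule whose head is in an honest region. If $s[1]=0$, the head is 1. So let $s[1]=1$, and suppose that no body variable is 0. Then the copy and the facts occurring in the body are genuine. For (W1), (W2), (W5), (W6), and all rules at hash levels, it follows directly that every variable is genuine.

For (W3) and (W4) at a symbol level, let $\omega$ be the first symbol of the genuine fact. Then $X(\kappa,\omega)=0$, so this variable is not in the body. In (W3), this means $\tau=\omega(i)$, so the child copy is genuine. In (W4), it means that $f$ begins with $\omega$, so $f$ is genuine. Again every variable is genuine.

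It remains to check the rules of the game.

- Rule (G1) is immediate.
- In (G2) and (G3), we may assume $\pi(\mathrm{Go}(R))\ne0$. If a reply is prescribed, the pair is open and the head is 1. Otherwise $R$ is honest, and either the rule is (G3) or $w=s_j$. This is impossible when $s[1]=0$: then $R=\varepsilon$, and there is no rule for $s_1$. When $s[1]=1$, either $w=s_j$ and all variables are genuine, or the $F$-variable of (G3) is 0.
- In (G4) and (G5), a genuine body has only genuine head variables. A body of value 1 comes from an open pair. Then a head variable of (G4) is 1, and so is the $\mathrm{Go}$-variable in (G5). The $F$-variables in (G5) are 1 as well, because either the layer is not armed or its polynomials were computed from $w$.
- In dishonest regions, (G6) holds by definition and (G7) holds by Claim 1. In honest regions, these rules have a 0 in the body or have only genuine variables. ⌟

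Finally, we show that $\pi$ is admissible. It is regular on the hash variables of every copy. By Claim 2, it therefore turns the all-$*$ pattern of a rule into a pattern. Every other pattern of the rule keeps its satisfying constant and stays regular.

The restriction of $\pi$ to a guard is a staircase. In an honest region with $s[1]=1$, its symbol is $*$ and its step is the last level $k$ at which $\kappa_k$ is genuine. In all other cases, its symbol is 1 and its step is the last level with $Y(\kappa_k)=1$.

Let this staircase have symbol $e$ and step $k$, and use it to fill the stars of a staircase $P$ with symbol $*$ and step $k'$. If $k<k'$, the result is the restriction of $\pi$. If $k>k'$, it is $P$ with $e$ in place of $*$. If $k=k'$, it has the zeros of both. This is again a staircase, because $P$ has no zero at its step if that step is a hash level. Patterns without stars are unchanged. □

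## 6 From retractions to bounded submodular width

**Theorem 6.1.** *Let $s[1]=1$ and let $\pi$ be as in Theorem 5.1. Then $A_\pi$ has submodular width at most 42.*

Fix an edge-dominated polymatroid $b$ on the hypergraph of $A_\pi$. Every element of $A_\pi$ lies in an edge, so it has $b$-value at most 1. All regions in this section are honest.

### 6.1 Cheap downward paths

Let $u$ be a node with genuine copy $\kappa$, and let $f$ be the genuine fact at its level. Let $G_u$ be the set of genuine $X$- and $Y$-variables of $\kappa$, and put
$$S_u=\{Y(\kappa)\}\cup X(\kappa,S(f))\subseteq G_u .$$
At symbol levels, $S_u=G_u$. For the child $v$ of $u$ at position $i$, put
$$E_v=\{Y(\kappa)\}\cup X(\kappa,E(i,\operatorname{out}(f,i)))\subseteq S_u .$$
Define $Z_u=\emptyset$ at level 1, and $Z_v=Z_u\cup E_v$. The free variables of the guard of $\kappa$ are $Z_u\cup G_u$. By Lemma 2.2,
$$b(Z_u\cup G_u)\le1.\tag{4}$$

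By (2) and Lemma 2.1, every node $u$ above the bottom level has a child $v$ with
$$b(S_u\mid Z_u)\le2\,b(E_v\mid Z_u)=2\big(b(Z_v)-b(Z_u)\big).\tag{5}$$
Choose one such child and call it *preferred*. Let $P_u$ be the union of the sets $S_{u'}$ over the path that starts at $u$ and follows preferred children to the bottom. Put $W_u=Z_u\cup P_u$.

**Lemma 6.2.** *$b(W_u)\le2$ for every node $u$.*

*Proof.* We show by induction from the bottom that $b(P_u\mid Z_u)\le2(1-b(Z_u))$, which implies the lemma. At the bottom level this follows from (4). Otherwise, let $v$ be the preferred child of $u$. Since $Z_v\subseteq Z_u\cup S_u$, submodularity gives
$$b(P_u\mid Z_u)\le b(S_u\mid Z_u)+b(P_v\mid Z_v).$$
Now apply (5) and the induction hypothesis. □

### 6.2 The decomposition

*Proof (of Theorem 6.1).* Identify $\operatorname{last}_\ell(R)$ with $\operatorname{first}_\ell(R')$ whenever $R'$ is an honest child of $R$. Call the resulting classes of gaps *cells*. A cell has at most three gaps, and $\delta^\downarrow$ is well defined for every cell $\delta$ above the bottom level.

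View each node as an edge joining the cells on its two sides, which we call its *ends*. At level $\ell$ this gives a tree $T_\ell$ of maximum degree at most 3. The tree $T_{\ell+1}$ arises from $T_\ell$ by subdividing each edge into the path formed by its children.

For every $\ell<L$, delete the preferred children from $T_{\ell+1}$. This removes one edge from each subdivided path. So every remaining component contains exactly one cell of the form $\delta^\downarrow$, and we say that $\delta$ *owns* the cells of this component. Note that
$$\text{if $v$ is a child of $u$, then each end of $v$ is owned by an end of $u$.}\tag{6}$$
Let $T$ consist of $T_1$, all these components, and all edges $\delta\delta^\downarrow$. It is a tree.

**Bags.** For a cell $\delta$ at a level of layer $j$, let $U_\delta$ consist of the following genuine variables:

- the $F$-variables of its gaps, of which there are at most 3;
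- the $\mathrm{Go}$- and $Q$-variables of each region whose first or last gap is in $\delta$, of which there are at most 9;
- the $C_{j-1}$- and $C_j$-variables of the region, if any, whose last gap is in $\delta$, of which there are at most 2.

Let $V_\delta$ be the union of $U_\delta$ and the sets $W_u$ for the at most three nodes $u$ with end $\delta$. By Lemma 6.2, $b(V_\delta)\le14+6=20$. The bag of $\delta$ is
$$V_\delta\cup V_{\operatorname{owner}(\delta)}\cup\{0,1\},$$
where the middle term is omitted at level 1. Its $b$-value is at most 42.

For every node $u$, attach to its left end a leaf with bag $Z_u\cup G_u\cup\{0,1\}$. By (4), this bag has $b$-value at most 3.

**Every edge is covered.** By Lemma 2.2, it suffices to cover the free variables of each scope.

Those of a guard lie in the leaf bag of its last genuine copy. Those of (W5), (W6), or a rule of the game lie in a single set $U_\delta$. Rule (W1) has only one variable.

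Now consider (W2), (W3), or (W4) for a copy $\kappa$ of a node $u$. The bag of $\delta^\downarrow$ contains $V_\delta\cup V_{\delta^\downarrow}$; at the bottom level, read $\delta^\downarrow$ as $\delta$.

- If $\kappa$ is not genuine, only $F$-variables can be free. They lie in $U_\delta\cup U_{\delta^\downarrow}$ for some cell $\delta$.
- If $\kappa$ is genuine and the rule is (W3) with a genuine copy of a child $v$ in its head, the free variables lie in $W_v\cup U_\delta$, where $\delta$ is the left end of $v$.
- If $\kappa$ is genuine and the rule is (W3) with any other head, the free variables lie in $G_u$. Indeed, a name in the body has the wrong outcome, so it is not genuine.
- If $\kappa$ is genuine and the rule is (W2) or (W4) at a hash level with a fact that is not genuine, the free variables again lie in $G_u$.
- In the remaining cases of (W2) and (W4), the fact is genuine or $G_u=S_u$. So the free variables lie in $S_u\cup U_\delta\cup U_{\delta^\downarrow}$ for an end $\delta$ of $u$.

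**The bags containing an element are connected.** The constants are in all bags. A variable of $G_u\setminus S_u$ occurs in one leaf only. Every other variable of a leaf also occurs in the adjacent bag. We may therefore ignore the leaves.

The set $V_\delta$ is placed in the bags of $\delta$ and of the cells it owns, and these form a connected subtree of $T$. It is thus enough to show that, for every variable $x$, the set $\Gamma=\{\delta:x\in V_\delta\}$ is connected through adjacency in $T$ and ownership.

For an $F$-variable, $\Gamma$ is a single cell. For a $C$-variable, it is a vertical chain of cells. For a $\mathrm{Go}$- or $Q$-variable of $R$, it consists of the two vertical chains at the sides of $R$, whose top cells are adjacent in $T_1$.

Finally, let $x\in S_u$, and consider the nodes $v$ with $x\in W_v$. These are:

- the node $u$ itself;
- the ancestors from which $u$ is reached by preferred steps;
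- the children $u'$ of $u$ with $x\in E_{u'}$, together with all their descendants.

They form a subtree of the tree of nodes. Its top node is at level 1 or is not preferred, so its two ends are adjacent in $T$. By (6), the ends of every other node in the subtree are owned by ends of its parent. Hence $\Gamma$ is connected. □

## 7 From the reduction to hardness

Theorems 4.1, 5.1, and 6.1 give the following unconditional statement.

**Theorem 7.1.** *Let $q$ be a prime with $n\le q\le n^{O(1)}$. Given a rigid system over $\mathbb F_q$ with $n$ variables, at most $n$ equations, and unknown solution $s$, one can construct in time $2^{O(n\log\log n/\log n)}$ a structure $A\in\mathcal A_{42}$ and a two-element structure $B$ such that $A\to B$ if and only if $s[1]=0$.*

*Proof.* If $s[1]=1$, then $A\not\to B$, and $A$ retracts onto a structure of submodular width at most 42. If $s[1]=0$, then $A$ retracts onto $B$, whose submodular width is at most 2. In both cases, the width of the core is no larger than that of the retract. □

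*Proof (of Theorem 1.4).* Fixed-parameter tractability is the unconditional part of Theorem 1.2. Suppose that there is a randomized polynomial-time algorithm, and reduce its error by repetition.

By Lemma 3.2, an instance of binary LWE is rigid with probability $1-o(1)$. Permuting the columns preserves rigidity, so $n$ applications of Theorem 7.1 recover all of $s$. The total time is $2^{O(n\log\log n/\log n)}$, contrary to Hypothesis 1.3. □

*Proof (of Corollary 1.5).* For the first statement we use padding, as in the introduction of [13]. Let $f(A)N^{O(1)}$ be the running time given by Theorem 1.2 for $\mathcal A_{42}$. Write $A^\circ$ for $A$ without its isolated elements. Let $\mathcal A'$ consist of those $A\in\mathcal A_{42}$ that have at least $f(A^\circ)$ isolated elements. This class is decidable and has the same cores as $\mathcal A_{42}$. Running the algorithm on $A^\circ$ solves $\mathrm{HOM}(\mathcal A')$ in polynomial time.

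For the second statement, every endomorphism of our structure $A$ fixes 0 and 1. So $A\to B$ holds exactly if the core of $A$ has two elements. □

*Remark* 7.2. The reduction also gives a quantitative bound. An algorithm for $\mathrm{HOM}(\mathcal A_{42})$ with running time $N^{o(\log\log N/(\log\log\log N)^2)}$ would solve binary LWE in time $2^{o(n/\log\log n)}$. This would already improve the order of the exponent in [8, 11].

## 8 Conclusions

Under Hypothesis 1.3, the agreement between polynomial time and fixed-parameter tractability in Grohe's theorem does not extend to unbounded arity. Moreover, polynomial-time solvability is not invariant under equivalence of queries. A core of bounded treewidth or bounded generalized hypertree width can be exploited without being found. A core of bounded submodular width can be hidden so well that no polynomial-time algorithm can exploit it.

The result does not decide the question in [13] about classes defined by hypergraphs. Our width bound holds for the core, and the hardness comes from the redundant part of the query.

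Two further questions remain. The first is the true exponent for $\mathrm{HOM}(\mathcal A_k)$. It is at most polylogarithmic in $N$, and Remark 7.2 suggests that it is at least roughly $\log\log N$. The second is whether a weaker assumption suffices, such as subexponential hardness of LWE.

Our construction is limited at the same point in both respects. The structure must contain the image of every guard under every possible retraction, and we achieve this by listing $2^{|\Sigma|}$ patterns for each symbol level. A symbol can therefore carry only $O(\log n)$ bits. A way around this cost could strengthen both the lower bound and its foundation.
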